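\documentclass[oneside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
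\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\gr}{gr}

\title{Curves over number fields without local systems of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a prime $\ell$. We show that on $100\%$ of the hyperelliptic curves of genus $g$ with a rational Weierstrass point over a number field, every $\Ql$-local system of rank less than $g$ is geometrically constant. The same holds for plane curves. No assumption is made on the coefficient field or on ramification. We deduce this from a Hilbert irreducibility theorem for local systems, which rests on a good reduction theorem whose excluded primes do not depend on the local system.
\end{abstract}

\maketitle

\section*{Introduction}

Landesman and Litt proved that the generic curve of genus $g$ has very few local systems: an $\ell$-adic local system of rank $r<\sqrt{g+1}$ on it has finite geometric monodromy \cite[\S9]{LL}. Their proof uses the mapping class group, which acts because the base field is a function field. For a curve over a number field, Litt showed that there are finitely many semisimple arithmetic local systems of given rank with coefficients in a \emph{fixed} finite extension of $\Q_\ell$ \cite{Litt}. These results leave a basic question open. Is there a curve of genus at least two over a number field which has no geometrically irreducible $\Ql$-local system of rank two?

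Hilbert's irreducibility theorem is the natural tool, and Serre's Frattini argument \cite[\S10.6]{SerreMW} applies to the local systems whose residual representation is defined over a given finite field. However, each finite field of characteristic $\ell$ costs a new thin set, and the union of these sets could contain every rational point. We overcome this by showing that one prime $p>r+1$ of good reduction bounds the residual fields of all local systems of rank $r$ at once, in terms of the reduction of the curve alone. This answers the question in a strong form (see Theorem \ref{main}):

\begin{theorem*}
Let $K$ be a number field and $\ell$ a prime. Consider one of the following families of smooth projective curves of genus $g$, with coefficients in $\cO_K$:
\begin{enumerate}
\item the curves $y^2=x^{2g+1}+c_1x^{2g}+\dots+c_{2g+1}$, for a fixed $g\geq2$;
\item the smooth plane curves of a fixed degree $d\geq4$.
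\end{enumerate}
For all curves $X$ in the family outside a set of density zero, every continuous representation $\pi_1(X)\to\GL_r(\Ql)$ with $r<g$ factors through $\Gal(\overline K/K)$.
\end{theorem*}

The bound on the rank has the right order of magnitude, since every curve in the first family carries a local system of rank $2g+1$ which is not geometrically constant (Remark \ref{sharp}). The question above is answered by the first family with $g\geq3$. To our knowledge, no such curve was known before.

\subsection*{Hilbert irreducibility}
The theorem follows from a statement about arbitrary families. Let $U\to B$ be a family of hyperbolic curves over a dense open subscheme $B\subseteq\mathbb A^m_K$, and let $\Pi$ be the fundamental group of a geometric fiber. The group $\pi_1(B)$ acts on the isomorphism classes of representations of $\Pi$. We prove the following (see Theorem \ref{hilbert}).

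\begin{theorem*}
Fix $\ell$, $r$ and $\delta$. All $b\in B(K)\cap\cO_K^m$ outside a set of density zero have the following property. Let $K'/K$ be an extension of degree at most $\delta$ and let $\rho\colon\pi_1(U_{b,K'})\to\GL_r(\Ql)$ be continuous. Then the class of $\rho|_\Pi$ has the same orbit under $\pi_1(B)$ as under $\Gal(\overline K/K)$.
\end{theorem*}

In particular, the conclusion of Landesman and Litt holds over number fields, for all extensions of bounded degree (see Corollary \ref{LLcor}):

\begin{corollary*}
Fix $\ell$, $\delta$ and $d\geq5$. For $100\%$ of the plane curves $X$ of degree $d$ over $K$, every $\Ql$-local system of rank $r<\sqrt{g+1}$ on $X_{K'}$, with $[K':K]\leq\delta$, has finite geometric monodromy.
\end{corollary*}

The exceptional sets depend on $\ell$ and $\delta$. We do not know how to treat all $\ell$, or all finite extensions of $K$, at the same time.

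\subsection*{Good reduction}
The arithmetic input is local (see Theorem \ref{goodred}):

\begin{theorem*}
Let $U$ be a curve with good reduction over a $p$-adic field of absolute ramification index $e$, and let $\ell\neq p$. If $re<p-1$, then the geometric monodromy representation of any $\Ql$-local system of rank $r$ on $U$ factors through the specialization map to the tame fundamental group of the special fiber.
\end{theorem*}

If $p$ does not divide the order of the residual monodromy group, this follows from Grothendieck's specialization theorem (see also \cite{Beckmann}). This is not enough for us, because every prime $p\neq\ell$ divides the order of $\GL_r(\F_{\ell^n})$ for some $n$. Petrov \cite[Prop.~6.1]{Petrov} and Zurbuchen \cite[\S2]{Zurbuchen} spread out a given geometrically irreducible local system over a dense open subset of an arithmetic base, but the subset depends on the local system. As in \cite{Zurbuchen}, we use purity to reduce to the generic point of the special fiber, and we detect the ramification there along sections. In that paper, discarding finitely many primes makes the ramification tame. Here no prime may be discarded, and the difficulty is the wild ramification.

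The closest earlier results in the wild case are those of Raynaud \cite{Raynaud}, Obus \cite{Obus} and Phillips \cite{Phillips}. They use stable reduction to treat three-point covers of the line, or one-point covers of an elliptic curve, whose group has a cyclic Sylow $p$-subgroup. Our Sylow subgroups are abelian but need not be cyclic, and our curve is arbitrary. Instead of stable reduction, we compare discriminants, in the spirit of the semicontinuity theorem of Deligne and Laumon \cite{Laumon}. The leading coefficients which we attach to characters are essentially residues of Kato's refined Swan conductors, and in rank one their regularity is a case of \cite[Thm.~7.1]{Kato}. We do not use Kato's theory.

\subsection*{Overview}
In Section 1, we study the characters of wild inertia which can occur in a local system of small rank. In Section 2, we prove the good reduction theorem; the main step is Proposition \ref{inequality}. In Section 3, we combine it with Deligne's finiteness theorem over finite fields to obtain Hilbert irreducibility. In Section 4, we show that a surface group has no nontrivial representation of rank less than $g$ which is fixed by enough Dehn twists, and we deduce the main theorem.

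\medskip
\begin{center}\textbf{Notations and conventions}\end{center}
\begin{itemize}
\item Representations of profinite groups are continuous. Base points are omitted, and $G_K$ is the absolute Galois group of a field $K$.
\item A \emph{family of curves} over $S$ is the complement $\cU=\cX\setminus\cZ$, where $\cX\to S$ is a smooth proper curve with geometrically connected fibers and $\cZ\subset\cX$ is a divisor, possibly empty, which is \'etale over $S$.
\item Densities in $\cO_K^m$ refer to the ordering by the largest absolute value of a coordinate at an infinite place.
\item Groups of characters are written additively. We write $\sw$ for the Swan conductor.
\item For a fixed prime $p$, we put $c:=p/(p-1)$.
\end{itemize}

\section{Characters of wild inertia}

This section attaches a slope and a leading coefficient to the characters of wild inertia that occur in local systems of small rank.

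In Sections 1 and 2, $K$ is a complete discretely valued field of characteristic zero, with ring of integers $\cO$ and algebraically closed residue field $k$ of characteristic $p$. We normalize the valuation by $v(p)=1$ and write $e$ for the absolute ramification index. We fix an integer $r\geq1$ with
\[
re<p-1,
\]
and a family of curves $\cU=\cX\setminus\cZ$ over $\cO$ with generic fiber $U$.

The special fiber defines an extension of $v$ to the function field $F$ of $U$. We extend it further to an algebraic closure $\overline F\supset\overline K$. Let $I\supset W$ be the inertia group and the wild inertia group, with fixed fields $F^{\mathrm{sh}}\subset F^t$, and put $T:=I/W$. Let $K^t$ be the maximal tame extension of $K$. Then $F^t=F^{\mathrm{sh}}K^t$ and $T=\Gal(K^t/K)$, and $W$ surjects onto $G_{K^t}$. The residue field $\kappa$ of $F^t$ is a separable closure of $k(\cX_k)$, and its value group is $\Z_{(p)}$.

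A compatible system of roots of a uniformizer of $K$ gives elements $\varpi^m\in K^t$ of valuation $m$, for $m\in\Z_{(p)}$, which are multiplicative in $m$. Let $\theta_m\colon T\to k^\times$ be the reduction of $\tau\mapsto\tau(\varpi^m)/\varpi^m$. The order of $\theta_m$ is the denominator of $em$. We also fix a primitive $p$-th root of unity $\zeta_p\in K^t$.

\subsection{Characters of order $p$}
Put $\Theta:=\Hom(W,\Q_p/\Z_p)$. A character in $\Theta$ is \emph{constant} if it factors through $G_{K^t}$. We recall the standard description of Kummer classes, see \cite[I.5]{FV} and \cite[Lem.~2-16]{Hyodo}.

\begin{remark}\label{kummer}
Let $M$ be a henselian discretely valued field containing $\zeta_p$, with $v(p)=1$ and $v(M^\times)\subset\Z_{(p)}$. A class in $M^\times/M^{\times p}$ which does not become trivial in an unramified extension has a representative of exactly one of the following types:
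\begin{enumerate}
\item[(i)] $1+y$, where $0<v(y)<c$ and $v(y)\notin p\Z_{(p)}$;
\item[(ii)] $1+z^py$, where $0<v(z^p)<c$ and $y$ is a unit whose residue is not a $p$-th power;
\item[(iii)] an element which is not the product of a $p$-th power and a principal unit.
\end{enumerate}
The \emph{level} of the class is $v(y)$, $v(z^p)$ or $0$ respectively. The type and the level depend only on the class. In type (i), so does $y$ modulo elements of larger valuation. These invariants do not change in a tame extension of $M$. In type (i), they do not change in any extension with value group contained in $\Z_{(p)}$, because there a $p$-th power $1+y$ with $0<v(y)<c$ has $v(y)\in p\Z_{(p)}$.
\end{remark}

We use $\zeta_p$ to identify $\Theta[p]$ with $(F^t)^\times/(F^t)^{\times p}$. By Remark \ref{kummer}, a nonzero $\psi\in\Theta[p]$ has a level, which we write as $c-R(\psi)$ with $0<R(\psi)\leq c$. The conditions $R(\psi)\leq R$ define a $T$-stable filtration of $\Theta[p]$, with graded pieces $\gr_R$. For $R<c$, the map $1+\varpi^{c-R}y\mapsto\overline y$ identifies $\gr_R$ with $\kappa$ if $R\notin p\Z_{(p)}$, and with $\kappa/\kappa^p$ otherwise.

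The group $T$ acts trivially on $\kappa$. It therefore acts on the Kummer classes of level $m$, modulo those of higher level, through $\theta_m$; this includes $m=0$. It acts on $\mu_p$ through $\theta_{1/(p-1)}=\theta_c$. Hence
\begin{equation}\label{action}
\tau\in T\text{ acts on }\gr_R\text{ as the scalar }\theta_{-R}(\tau).
\end{equation}

Since $T$ is procyclic of order prime to $p$, we have $\Theta=\bigoplus_{p\nmid n}\Theta^{(n)}$, where $\Theta^{(n)}$ is the kernel of the $n$-th cyclotomic polynomial evaluated at a generator of $T$.

\begin{definition}
A character is \emph{small} if it lies in $\Theta_r:=\bigoplus_{n\leq r}\Theta^{(n)}$.
\end{definition}

A character whose $T$-orbit has at most $r$ elements is small. The next lemma is where the inequality $re<p-1$ enters.

\begin{lemma}\label{small}
Let $\psi$ be a small character of order $p$ and put $R:=R(\psi)$. Then $\theta_R$ has order at most $r$, we have $R\in\Z_{(p)}^\times$, and $1/(p-1)<R<c$. In particular, $\psi$ is of type \textup{(i)}.
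\end{lemma}

\begin{proof}
The image of $\psi$ in $\gr_R$ is nonzero, so \eqref{action} shows that $\theta_R$ has some order $n\leq r$. Thus $R=i/(ne)$ for an integer $i\geq1$. From $R\leq p/(p-1)$ and $ne<p-1$ we get $i<p$ and $R>1/(p-1)$. Hence $R$ is a unit of $\Z_{(p)}$. Since $c\in p\Z_{(p)}$, we have $R\neq c$, and the level $c-R$ is a unit as well.
\end{proof}

\subsection{Slopes and leading coefficients}

\begin{definition}
Let $\chi$ be a small character of order $p^j>1$. Put $\psi:=p^{j-1}\chi$ and represent $\psi$ by $1+\varpi^{c-R(\psi)}y$ with $y$ a unit. The \emph{slope} and the \emph{leading coefficient} of $\chi$ are
\[
\sigma(\chi):=R(\psi)+j-1,\qquad a(\chi):=\overline y\in\kappa^\times.
\]
We put $\sigma(0):=0$.
\end{definition}

All slopes lie in $\frac1{r!\,e}\Z$. The number $R(\psi)$ lies in an open interval of length one, so $\sigma(\chi)$ determines both $j$ and $R(\psi)$, and a character of larger order has larger slope.

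\begin{lemma}\label{additive}
Let $\chi,\chi'$ be small characters with $\chi\neq0$.
\begin{enumerate}
\item If $\sigma(\chi')<\sigma(\chi)$, then $\chi+\chi'$ has the same slope and leading coefficient as $\chi$.
\item Suppose $\sigma(\chi')=\sigma(\chi)$. If $a(\chi)+a(\chi')\neq0$, then $\chi+\chi'$ has slope $\sigma(\chi)$ and leading coefficient $a(\chi)+a(\chi')$. Otherwise it has smaller slope.
\item For every $b\in k^\times$ there is a small constant character $\xi$ with $\sigma(\xi)=\sigma(\chi)$ and $a(\xi)=b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p^j$ be the order of $\chi$ and put $R:=R(p^{j-1}\chi)$. For (1) and (2), multiply by $p^{j-1}$ and add in $\gr_R=\kappa$.

For (3), let $n\leq r$ be the order of $\theta_R$ and lift $b$ to $\tilde b\in\cO$. The class of $1+\varpi^{c-R}\tilde b$ is constant. Its component $\psi$ in $\Theta^{(n)}$ is constant too, and has the same image in $\gr_R$ by \eqref{action}. The group $G_K$ has cohomological dimension at most one \cite[II.3.3]{SerreCG}, so the group of constant characters is divisible. So is its direct summand of small constant characters. We take $\xi$ in this summand with $p^{j-1}\xi=\psi$.
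\end{proof}

The definition of the slope is explained by the following classical computation.

\begin{lemma}\label{swan}
Let $M$ be as in Remark \ref{kummer}, with absolute ramification index $e_M$. Let $\chi$ be a character of $G_M$ of order $p^j$ which cuts out an extension of ramification index $p^j$. Suppose that $p^{j-1}\chi$ is of type \textup{(i)} and of level $c-R$, with $R>1/(p-1)$. Then $\sw(\chi)=e_M(R+j-1)$.
\end{lemma}

\begin{proof}
The extension is defined by an Eisenstein polynomial. Its ramification groups do not change if we replace $M$ by a complete extension with the same uniformizer and perfect residue field. For $j=1$, the formula is the usual one for a Kummer extension \cite[III.2]{FV}. In general, we use induction and the following fact about totally ramified cyclic $p$-extensions: if $\sw(p\chi)>e_M/(p-1)$, then $\sw(\chi)=\sw(p\chi)+e_M$. See \cite{Wyman} or \cite{Marshall}.
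\end{proof}

\section{The good reduction theorem}

We keep the notation of Section 1. For every finite extension $\cO'$ of $\cO$, restriction to the special fiber identifies $\pi_1(\cU_{\cO'})$ with the tame fundamental group $\pi_1^t(\cU_k)$. This defines the surjective specialization map $\mathrm{sp}\colon\pi_1(U_{\overline K})\to\pi_1^t(\cU_k)$, see \cite[XIII.2]{SGA1}.

\begin{theorem}\label{goodred}
Let $\ell\neq p$ and let $\rho\colon\pi_1(U)\to\GL_r(\Ql)$ be a representation, where $re<p-1$. Then the restriction of $\rho$ to $\pi_1(U_{\overline K})$ factors through $\mathrm{sp}$.
\end{theorem}

The plan is as follows. The group $W$ acts through small characters, and we have to show that they are constant. Their leading coefficients are algebraic functions on the proper curve $\cX_k$. A pole of such a function makes the conductor grow as one moves into the corresponding residue disc. On the other hand, the discriminant of a cover at a point of the disc is bounded by the discriminant at the generic point of the special fiber. This gives an inequality for the sum of the orders of all leading coefficients. Adding constant characters removes the zeros from this sum and keeps the poles, so there are no poles.

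\begin{remark}
The bound cannot be relaxed. Let $K$ be the subfield of index $r$ in $W(k)[1/p](\zeta_p)$, so that $re=p-1$. A Kummer character of order $p$ on $\mathbb G_{m,K(\zeta_p)}$ induces a local system of rank $r$ on $\mathbb G_{m,K}$. Its local monodromy has order $p$, so it does not factor through $\mathrm{sp}$.
\end{remark}

\subsection{The discriminant inequality}

\begin{definition}
Let $K'\subset K^t$ be finite over $K$, and let $V\to U_{K'}$ be a connected finite \'etale Galois cover with group $G$. Let $P\subseteq G$ be the image of $W$. The cover is \emph{small} if $P$ is abelian and its character group $P^\vee\subset\Theta$ consists of small characters.
\end{definition}

\begin{remark}\label{enlarge}
Let $V$ be small and let $\Xi$ be a finite group of small constant characters. After enlarging $K'$ inside $K^t$, the extension of $K^t$ cut out by $\Xi$ descends to an abelian extension $K''/K'$. A connected component of $V\times_{K'}K''$ is then a small cover with character group $P^\vee+\Xi$.
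\end{remark}

By a \emph{place} of $\kappa$ we mean a nontrivial real valuation which is trivial on $k$.

\begin{proposition}\label{inequality}
For every small cover and every place $w$ of $\kappa$, we have
\[
\sum_{0\neq\chi\in P^\vee}w(a(\chi))\geq0.
\]
\end{proposition}

We first pull the cover back to a disc over which classical ramification theory applies.

\begin{lemma}\label{disc}
In this situation, there are a finite extension $K_1\subset K^t$ of $K'(\zeta_p)$, with ring of integers $\cO_1$, and a $G$-torsor $\cY$ over $A[1/p]$, where $A:=\cO_1[[s]]$, with the following properties. Let $M$ be the henselization of $\Frac A$ at the prime generated by a uniformizer of $\cO_1$; its residue field is $k((s))$.
\begin{enumerate}
\item The torsor $\cY_M$ is induced from a Galois extension $E/M$ with group $P$ and ramification index $|P|$.
\item There is $\lambda>0$ such that each $\psi\in P^\vee$ of order $p$ is represented in $M$ by $1+\varpi^{c-R(\psi)}y_\psi$, where $y_\psi$ is a unit and $\ord_s(\overline y_\psi)=\lambda\,w(a(\psi))$.
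\end{enumerate}
\end{lemma}

\begin{proof}
Choose $K_1$ so large that the inertia group of $FK_1$ has image $P$ in $G$. Let $x\in\cX_k$ be the center of $w$. Write the completed local ring of $\cX_{\cO_1}$ at $x$ as $\cO_1[[t]]$, in such a way that $\cZ$ is contained in $\{t=0\}$ near $x$. Let $M_0$ be the henselization of its fraction field along the special fiber. Extend $FK_1\to M_0$ to an embedding of valued fields $\overline F\to\overline M_0$ which induces a positive multiple of $w$ on $\kappa$.

Let $M'\subset\overline M_0$ be an extension of $M_0$ with value group contained in $\Z_{(p)}$. By Lemma \ref{small} and Remark \ref{kummer}, no character of $P$ of order $p$ becomes trivial on the wild inertia group of $M'$. Hence the inertia group of $M'$ has image exactly $P$ in $G$. This applies to all fields below.

We pull back $V$ to $\cO_1[[t]][1/pt]$ and make three substitutions. First, we replace $t$ by a root of $t$. By Abhyankar's lemma in residue characteristic zero, the torsor then extends to $\cO_1[[t]][1/p]$. This property is preserved by the next two substitutions.

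Second, let $M_j$ be the henselization of $\Frac\cO_1[[t^{1/p^j}]]$ along the special fiber, and let $E_j/M_j$ be the Galois extension defined by the torsor. The union $M_\infty$ of the $M_j$ is discretely valued with perfect residue field. Therefore $E_\infty/M_\infty$ has ramification index $|P|$. For large $j$, the field $E_j$ contains a uniformizer of $E_\infty$. Then the ramification index of $E_j/M_j$ equals the order of its inertia group, so its residue extension is separable. We replace $t$ by $t^{1/p^j}$.

Third, write this residue extension as $k((s))/k((t))$ with $t=\overline f(s)$, and lift $\overline f$ to $f\in s\cO_1[[s]]$. The map $\cO_1[[t]]\to A$, $t\mapsto f$, is finite, and it identifies $M$ with the maximal unramified subextension of $E_j/M_j$. This gives (1).

Over the maximal tame extension of $M$, the class of $\psi$ is the image of its class over $F^t$. It is of type (i), with level $c-R(\psi)$ and leading coefficient $a(\psi)$. Since these invariants do not change in tame extensions, we obtain (2).
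\end{proof}

\begin{proof}[Proof (Prop.~\ref{inequality})]
We use the data of Lemma \ref{disc} and put $\nu(\chi):=\lambda\,w(a(\chi))\in\Z$. For $N$ prime to $p$, let $K_N\subset K^t$ be the extension of $K_1$ of degree $N$. Let $\cO_N$ be its ring of integers, $e_N=Ne_1$ its absolute ramification index, and $\pi_N:=\varpi^{1/e_N}$.

Let $C_N$ be the normalization of $A_N:=\cO_N[[s]]$ in the pullback of $\cY$. It is finite over $A_N$ and normal of dimension two. Hence it is Cohen--Macaulay, and so it is free over $A_N$. Its discriminant is invertible in $A_N[1/p]$, so it is a unit times $\pi_N^{\Delta_N}$ for some $\Delta_N$. We compute $\Delta_N$ at the prime $(\pi_N)$. The extension $EK_N/MK_N$ still has ramification index $|P|$. The conductor-discriminant formula \cite[VI.3]{SerreLF} and Lemma \ref{swan} give
\begin{equation}\label{generic}
\Delta_N=\frac{|G|}{|P|}\sum_{\chi\neq0}\bigl(e_N\sigma(\chi)+1\bigr).
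\end{equation}

Let $x_N\colon A_N\to\cO_N$ be the section $s\mapsto\pi_N^p$, and let $\Delta_N'$ be the exponent of the discriminant of the \'etale $K_N$-algebra $x_N^*\cY$. Since $C_N\otimes_{A_N}\cO_N$ is an order in this algebra, we have
\begin{equation}\label{order}
\Delta_N'\leq\Delta_N.
\end{equation}

It remains to compute $\Delta_N'$ for one $N$. Let $K^*$ be a nonprincipal ultraproduct of the fields $K_N$. It is henselian for the valuation $\ord^*=(\ord_{\pi_N})_N$. It is therefore also henselian for the coarsening $v^*$ of $\ord^*$ obtained by dividing the value group by its convex subgroup $\Z$. Let $f=\pi_1^if_0\in A$, where the reduction of $f_0$ in $k[[s]]$ has finite order $j$. Then
\[
\ord_{\pi_N}x_N(f)=iN+jp\qquad\text{for }N>jp.
\]
Thus the $x_N$ define an embedding $\Frac A\to K^*$, and $v^*$ induces the $\pi_1$-adic valuation on $\Frac A$. The embedding extends to the henselization $M$. A unit $y$ of $M$ agrees modulo $\pi_1$ with an element of $\Frac A$, so $\ord^*(y)=p\ord_s(\overline y)$.

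The $P$-torsor $E$, the isomorphism of its induced $G$-torsor with $\cY_M$, and the Kummer presentations in Lemma \ref{disc}(2) are all defined over a finitely generated $A[1/p]$-subalgebra $\Lambda\subset M$. The algebra $\Lambda$ is finitely presented. Hence, for all $N$ in a set belonging to the ultrafilter, $x_N$ extends to a map $\Lambda\to K_N$ under which each $y_\psi$ has order $p\nu(\psi)$.

For such $N$, the torsor $x_N^*\cY$ is induced from a homomorphism $\phi\colon G_{K_N}\to P$. If $\psi$ has order $p$, then $\psi\circ\phi$ is the Kummer class of an element $1+y$ with
\[
\ord_{\pi_N}(y)=e_N\bigl(c-R(\psi)\bigr)+p\nu(\psi).
\]
This integer is prime to $p$. If $N$ is large, then $\psi\circ\phi$ is thus of type (i), with level $c-R'$ and $R'=R(\psi)-p\nu(\psi)/e_N>1/(p-1)$. In particular $\phi$ is surjective. As $k$ is algebraically closed, it cuts out a totally ramified extension. Lemma \ref{swan} now gives $\sw(\chi\circ\phi)=e_N\sigma(\chi)-p\nu(\chi)$ for all $\chi\neq0$. Hence
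\[
\Delta_N'=\frac{|G|}{|P|}\sum_{\chi\neq0}\bigl(e_N\sigma(\chi)-p\nu(\chi)+1\bigr).
\]
Together with \eqref{generic} and \eqref{order}, this shows $\sum_{\chi\neq0}\nu(\chi)\geq0$.
\end{proof}

\subsection{Constancy of the characters}
In Proposition \ref{inequality}, zeros could still compensate for poles. We now exclude this.

\begin{lemma}\label{nopoles}
For every small cover and every nonzero $\chi\in P^\vee$, we have $a(\chi)\in k$.
\end{lemma}

\begin{proof}
Suppose not. Among the characters with $a(\chi)\notin k$, choose $\chi_0$ of largest slope $\sigma_0$, and let $p^j$ be its order. There is a place $w$ with $w(a(\chi_0))<0$. Let $S$ be the finite set consisting of $0$ and the leading coefficients of $P^\vee$. For each $a\in S$, there is at most one $b\in k$ with $w(a+b)>0$. Hence there is $C\geq0$ such that $w\leq C$ on the nonzero elements of $S+k$.

Let $h\geq1$. Choose $b_1,\dots,b_h\in k$ which are linearly independent over $\F_p$ modulo the $\F_p$-span of $S$. By Lemma \ref{additive}(3), there are small constant characters $\xi_i$ of slope $\sigma_0$ with $a(\xi_i)=b_i$. They generate a group $\Xi\cong(\Z/p^j)^h$. The leading coefficient of a nonzero element of $\Xi$ is a nonzero $\F_p$-linear combination of the $b_i$. If the integers $n_i$ are not all divisible by $p$, then $\sum n_i\xi_i$ has slope $\sigma_0$ and leading coefficient $\sum n_ib_i$. It follows that $P^\vee\cap\Xi=0$. By Lemma \ref{additive}, every nonzero element of $P^\vee\oplus\Xi$ has its leading coefficient in $S+k$.

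Call $\xi\in\Xi$ \emph{good} if $\sigma(\xi)=\sigma_0$ and $w(a+a(\xi))\leq0$ for all $a\in S$. The proportion of elements which are not good is at most $\varepsilon:=(|S|+1)p^{-h}$. Let $\xi$ be good and $\chi\in P^\vee$. Then
\[
a(\chi+\xi)=
\begin{cases}
a(\chi)\in k^\times&\text{if }\sigma(\chi)>\sigma_0,\\
a(\chi)+a(\xi)&\text{if }\sigma(\chi)=\sigma_0,\\
a(\xi)\in k^\times&\text{if }\sigma(\chi)<\sigma_0.
\end{cases}
\]
In all cases $w(a(\chi+\xi))\leq0$, and for $\chi=\chi_0$ the value is $w(a(\chi_0))$. For large $h$, we obtain
\[
\sum_{0\neq\eta\in P^\vee\oplus\Xi}w(a(\eta))\leq|\Xi|\Bigl((1-\varepsilon)\,w(a(\chi_0))+\varepsilon|P|C\Bigr)<0.
\]
This contradicts Proposition \ref{inequality} for the cover of Remark \ref{enlarge}.
\end{proof}

\begin{lemma}\label{constant}
For every small cover, all characters in $P^\vee$ are constant.
\end{lemma}

\begin{proof}
Let $\Psi$ be the sum of $P^\vee$ and the group of small constant characters. By Remark \ref{enlarge} and Lemma \ref{nopoles}, every nonzero element of $\Psi$ has its leading coefficient in $k$. Suppose that $\Psi$ contains a character which is not constant, and choose one, $\chi$, of least slope. By Lemma \ref{additive}(3), there is a small constant $\xi$ of the same slope with $a(\xi)=-a(\chi)$. Then $\chi+\xi\in\Psi$ is not constant and has smaller slope, a contradiction.
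\end{proof}

\begin{proof}[Proof (Thm.~\ref{goodred})]
We may assume that $\rho$ takes values in $\GL_r(\cO_L)$, with $L$ finite over $\Q_\ell$. Let $\rho_n$ be its reduction modulo the $n$-th power of the maximal ideal, and let $V\to U$ be the cover defined by $\rho_1$. The group $W$ is pro-$p$ and the kernel of reduction is pro-$\ell$, so $\rho(W)$ is isomorphic to the finite $p$-group $P=\rho_1(W)$. The irreducible representations of $P$ have $p$-power dimension, and $r<p$. Hence $\rho|_W$ is a sum of $r$ characters. They generate $P^\vee$, and $T$ permutes them. Therefore $V$ is small.

By Lemma \ref{constant}, $\rho$ is trivial on the kernel of $W\to G_{K^t}$. Since $I/W=\Gal(K^t/K)$, this is also the kernel of $I\to G_K$. By compactness, for each $n$ there is a finite extension $K'/K$ over which $\rho_n$ is unramified at the generic point of the special fiber. By Zariski--Nagata purity, $\rho_n|_{\pi_1(U_{K'})}$ factors through $\pi_1(\cU_{\cO'})=\pi_1^t(\cU_k)$, where $\cO'$ is the ring of integers of $K'$. Thus every $\rho_n$ is trivial on the kernel of $\mathrm{sp}$, and so is $\rho$.
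\end{proof}

\section{Hilbert irreducibility for local systems}

We now turn to families. From here on, $K$ is a number field, $B\subseteq\mathbb A^m_K$ is a dense open subscheme, and $U\to B$ is a family of curves with hyperbolic fibers. Let $\Pi$ be the fundamental group of a geometric fiber. The homotopy exact sequence gives a map $\pi_1(B)\to\Out(\Pi)$. For $b\in B(K)$, the outer Galois action on $\pi_1(U_{\overline b})\cong\Pi$ is its composite with the section $G_K\to\pi_1(B)$ defined by $b$.

\begin{theorem}\label{hilbert}
Fix a prime $\ell$ and integers $r,\delta\geq1$. All $b\in B(K)\cap\cO_K^m$ outside a set of density zero have the following property. For every extension $K'/K$ of degree at most $\delta$ and every representation $\rho\colon\pi_1(U_{b,K'})\to\GL_r(\Ql)$, the class of $\rho|_\Pi$ has the same orbit under $\pi_1(B)$ as under $G_K$.
\end{theorem}

We fix a large auxiliary prime and restrict to the points $b$ with good reduction there. For these points, Theorem \ref{goodred} places all local systems on finitely many curves over a finite field. This bounds their residual fields, so that one thin set suffices. At the end, we let the auxiliary prime grow.

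Choose $M_0\geq1$ and a nonzero polynomial $f\in\cO_K[x_1,\dots,x_m]$ such that, after shrinking $B$ to $\{f\neq0\}$, the family extends to a family of curves $\cU$ over $\cB:=\{f\neq0\}\subseteq\mathbb A^m_{\cO_K[1/M_0]}$. The shrinking removes a set of density zero and does not change the image of $\pi_1(B)$ in $\Out(\Pi)$.

\begin{proposition}\label{field}
Let $\mathfrak p$ be a prime of $K$ which is unramified over a prime $p>r\delta+1$ not dividing $\ell M_0$. There is a finite field $\F\subset\overline\F_\ell$ with the following property. Let $b\in\cO_K^m$ with $f(b)\notin\mathfrak p$, and let $K'$ and $\rho$ be as in Theorem \ref{hilbert}. Then the characteristic polynomial of $\rho(\gamma)$ reduces to an element of $\F[x]$ for every $\gamma\in\Pi$.
\end{proposition}

\begin{proof}
Let $\F_q=\cO_K/\mathfrak p$, let $\beta\in\cB(\F_q)$ be the reduction of $b$, and choose a prime of $K'$ above $\mathfrak p$. Its absolute ramification index is at most $\delta$. We apply Theorem \ref{goodred} over the completion of the maximal unramified extension of the local field. It shows that $\rho|_\Pi=\rho_0\circ\mathrm{sp}$ for a representation $\rho_0$ of $\pi_1^t(\cU_\beta\otimes\overline\F_q)$.

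The map $\mathrm{sp}$ is surjective and compatible with the outer action of the decomposition group. Hence the class of $\rho_0$ is fixed by the Frobenius of $\F_{q^{\delta!}}$. Each irreducible constituent of $\rho_0$ is then fixed by the Frobenius of $\F_{q^n}$, where $n:=\delta!\,r!$. It therefore extends to an irreducible tame Weil sheaf on $\cU_\beta\otimes\F_{q^n}$.

On a smooth curve over a finite field of characteristic different from $\ell$, there are only finitely many irreducible tame lisse Weil $\Ql$-sheaves of given rank, up to twisting by characters of the ground field. This is Deligne's finiteness theorem \cite[Thm.~2.1]{EK}, which rests on \cite{Lafforgue}. As $\cB(\F_q)$ is finite, there are finitely many possibilities for $\beta$ and the semisimplification of $\rho_0$. Each of them is defined over a finite extension of $\Q_\ell$, and we take for $\F$ the compositum of the residue fields.
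\end{proof}

Let $\F$ be a finite field of characteristic $\ell$. Let $N\subseteq\Pi$ be the intersection of the kernels of all homomorphisms $\Pi\to\GL_r(\F)$. It is open and characteristic, since $\Pi$ is topologically finitely generated. Let $\Pi_\F$ be the quotient of $\Pi$ by the kernel of the map from $N$ to its maximal pro-$\ell$ quotient. Let $Q_\F$ be the image of $\pi_1(B)$ in $\Out(\Pi_\F)$. The following lemma is Serre's argument \cite[\S10.6]{SerreMW}.

\begin{lemma}\label{frattini}
The set of $b\in B(K)$ for which $G_K\to Q_\F$ is not surjective is thin.
\end{lemma}

\begin{proof}
The group $\Pi_\F$ is topologically finitely generated and has an open pro-$\ell$ subgroup. Hence $\Aut(\Pi_\F)$ has an open pro-$\ell$ subgroup \cite[Thm.~5.7]{DDMS}, and $Q_\F$ has an open normal pro-$\ell$ subgroup $Q_0$.

Put $M_1:=\ell\,[\Pi:N]$. The outer action of $\pi_1(B)$ on the largest quotient of $\Pi$ whose order involves only primes dividing $M_1$ factors through $\pi_1(\cB[1/M_1])$, see \cite[XIII]{SGA1} and \cite[Prop.~2.7]{Stix}. Thus $Q_\F$ is a quotient of $\pi_1(\cB[1/M_1])$. This group has finitely many open subgroups of each index \cite{HH}. Therefore $\Hom(Q_0,\Z/\ell)$ is finite, and the Frattini subgroup $\Phi$ of $Q_0$ is open. It is normal in $Q_\F$ and contained in the Frattini subgroup of $Q_\F$. So a closed subgroup which surjects onto the finite group $Q_\F/\Phi$ is all of $Q_\F$. The claim follows from Hilbert's irreducibility theorem for the corresponding finite cover of $B$.
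\end{proof}

\begin{proof}[Proof (Thm.~\ref{hilbert})]
Let $\mathfrak p$ and $\F$ be as in Proposition \ref{field}, with $f$ nonzero modulo $\mathfrak p$. Suppose that $f(b)\notin\mathfrak p$ and that $G_K\to Q_\F$ is surjective. For $\rho$ as in the theorem, the semisimplified reduction of $\rho|_\Pi$ can be realized over $\F$ by \cite[Lem.~6.13]{DS}. It is thus trivial on $N$. Hence $\rho(N)$ is a pro-$\ell$ group, and $\rho|_\Pi$ factors through $\Pi_\F$. Both orbits in the theorem are then equal to the orbit under $Q_\F$.

The exceptional points therefore either satisfy $f(b)\in\mathfrak p$ or lie in the thin set of Lemma \ref{frattini}. Thin sets have density zero \cite[\S13.1]{SerreMW}. So the upper density of the exceptional set is at most $\deg(f)/|\cO_K/\mathfrak p|$. The exceptional set does not depend on $\mathfrak p$, and $\mathfrak p$ can be chosen with arbitrarily large norm.
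\end{proof}

\section{Hyperelliptic curves and plane curves}

Theorem \ref{hilbert} reduces the main theorem to a question in topology: which representations of a surface group are fixed by the monodromy of the family? Fixed points and finite orbits of the full mapping class group are studied in \cite{BGMW}, \cite{Kasahara} and \cite{LL}. For $g\geq3$, the hyperelliptic monodromy group has infinite index, so we give a direct argument.

\subsection{Representations fixed by Dehn twists}
Let $\Sigma$ be a closed oriented surface of genus $g\geq2$.

\begin{definition}
A subgroup $\Gamma$ of the mapping class group of $\Sigma$ is \emph{of Lefschetz type} if its image in $\Sp(H_1(\Sigma,\Q))$ is Zariski dense and there is a $\Gamma$-orbit $\mathcal V$ of simple closed curves such that:
\begin{enumerate}
\item the Dehn twists about the curves in $\mathcal V$ lie in $\Gamma$;
\item $\mathcal V$ contains $g$ disjoint curves with connected complement;
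\item the curves in $\mathcal V$ normally generate $\pi_1(\Sigma)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{top}
Let $\Gamma$ be of Lefschetz type and let $\Omega$ be an algebraically closed field of characteristic zero. A representation $\rho\colon\pi_1(\Sigma)\to\GL_r(\Omega)$ with $r<g$ whose class is fixed by $\Gamma$ is trivial.
\end{proposition}

The $g$ disjoint twists give $g$ commuting automorphisms of the algebra spanned by the image of $\rho$. We show that there is no room for so many. For automorphisms of finite order, we need the following estimate.

\begin{lemma}\label{rank}
Let $q$ be a prime and $\mathcal A=\prod_i M_{s_i}(\Omega)$. An elementary abelian $q$-subgroup $H$ of the group of $\Omega$-algebra automorphisms of $\mathcal A$ has rank at most $\sum s_i$.
\end{lemma}

\begin{proof}
Suppose first that $H\subset\PGL_s(\Omega)$. Commutators of lifts define an alternating pairing on $H$. Let $Z$ be its radical and write $|H/Z|=q^{2n}$. The lifts of $Z$ decompose $\Omega^s$ into $u$ simultaneous eigenspaces, each of dimension divisible by $q^n$. The group $Z$ embeds in a torus of dimension $u-1$. So $H$ has rank at most $2n+u-1\leq q^nu\leq s$.

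In general, we may assume that $H$ permutes the factors transitively. Say there are $u$ factors, of size $s$. The stabilizer of one factor has index $u$, and it acts faithfully on that factor because $H$ is abelian. Hence $H$ has rank at most $\log_q u+s\leq us$.
\end{proof}

\begin{proof}[Proof (Prop.~\ref{top})]
Choose standard generators $a_1,b_1,\dots,a_g,b_g$ such that the $a_i$ represent the curves in (2). The twist about the $i$-th curve, or its inverse, is represented by the automorphism $t_i$ which sends $b_i$ to $b_ia_i$ and fixes the other generators. The $t_i$ commute. Since $\mathcal V$ is one orbit and the class of $\rho$ is fixed, the images under $\rho$ of all curves in $\mathcal V$ have the same order $n\in\{1,2,\dots,\infty\}$. By (3), $\rho$ is trivial if $n=1$.

We first assume that $\rho$ is semisimple. Suppose $1<n<\infty$. Let $\mathcal A$ be the semisimple algebra spanned by the image of $\rho$. Each $t_i$ induces an automorphism of $\mathcal A$. The product $\prod t_i^{k_i}$ acts trivially if and only if $\rho(a_i)^{k_i}=1$ for all $i$. Thus $(\Z/n)^g$ acts faithfully on $\mathcal A$. Lemma \ref{rank} gives $g\leq r$, a contradiction.

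Suppose $n=\infty$. Let $(\rho',V')$ be an irreducible constituent of $\rho$, and let $J'$ be the set of $i$ for which $\rho'(a_i)$ has infinite order. These sets cover $\{1,\dots,g\}$ as $\rho'$ varies, so it suffices to prove $|J'|<\dim V'$. There is $N\geq1$ such that each $t_i^N$ fixes the class of $\rho'$, and so is realized by conjugation by some $A_i\in\GL(V')$. By Schur's lemma, the $A_i$ commute up to scalars, which are roots of unity. After replacing $N$ by a multiple, they commute. Choose a common eigenvector, with eigenvalues $\lambda_i$, and put
\[
E_J:=\bigcap_{j\in J}\ker(A_j-\lambda_j)\neq0\qquad\text{for }J\subseteq J'.
\]
The space $E_J$ is stable under all $\rho'(a_i)$ and under $\rho'(b_i)$ for $i\notin J$. For $j\in J'$, the operator $A_j$ is not a scalar, because $\rho'(a_j)^N\neq1$. So if $J$ is not empty, then $E_J\neq V'$, and by irreducibility $E_J$ is not stable under $\rho'(b_i)$ for some $i\in J$. This forces $E_J\subsetneq E_{J\setminus\{i\}}$. Removing indices one at a time gives a chain of $|J'|$ strict inclusions from $E_{J'}\neq0$ to $V'$. Hence $|J'|<\dim V'$.

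Now let $\rho$ be arbitrary, with underlying space $V$. Its semisimplification is trivial by the above, so $\rho$ is unipotent. Suppose it is not trivial. Let $V_1\subset V$ be the invariants and $V_2\neq0$ the invariants of $V/V_1$. Then $\rho-1$ induces a nonzero linear map
\[
\phi\colon H_1(\Sigma,\Omega)\to\Hom(V_2,V_1).
\]
For every $\gamma\in\Gamma$, the map $\phi\circ\gamma$ is obtained from $\phi$ by an element of $\GL(V_1)\times\GL(V_2)$. So the kernel of $\phi$ is $\Gamma$-stable, and hence zero. The stabilizer of the image of $\phi$ in $\GL(V_1)\times\GL(V_2)$ thus acts on $H_1(\Sigma,\Omega)$, through an algebraic group which contains the image of $\Gamma$ and hence $\Sp_{2g}$. Comparing the dimensions of maximal tori gives $g\leq\dim V_1+\dim V_2\leq r$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{main}
Let $K$ be a number field and $\ell$ a prime. Let $X\to B$ be the family of smooth projective curves $y^2=x^{2g+1}+c_1x^{2g}+\dots+c_{2g+1}$ with $g\geq2$, or the family of smooth plane curves of degree $d\geq4$ and genus $g$. Here $B$ is open in the affine space of coefficients. For all integral points $b$ outside a set of density zero, every representation $\pi_1(X_b)\to\GL_r(\Ql)$ with $r<g$ is trivial on $\pi_1(X_{\overline b})$.
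\end{theorem}

\begin{proof}
Embed $K$ in $\mathbb C$, and let $\Gamma$ be the image of the topological fundamental group of $B(\mathbb C)$ in the mapping class group of a fiber $\Sigma$. We check that $\Gamma$ is of Lefschetz type.

In the hyperelliptic case, $\Gamma$ is generated by the twists about a chain of simple closed curves $\alpha_1,\dots,\alpha_{2g}$, and its image in $\Sp_{2g}(\Z)$ has finite index \cite{ACampo}. Consecutive curves of the chain meet once, so the $\alpha_i$ lie in one $\Gamma$-orbit. The curves $\alpha_1,\alpha_3,\dots,\alpha_{2g-1}$ are disjoint with connected complement. The complement of the whole chain is a disc, so the $\alpha_i$ normally generate $\pi_1(\Sigma)$.

For plane curves, let $\mathcal V$ be the set of vanishing cycles. It is one orbit, since the discriminant is irreducible, and the twists lie in $\Gamma$ by the Picard--Lefschetz formula. By Lefschetz's theorem, the quotient of $\pi_1(\Sigma)$ by the vanishing cycles is $\pi_1(\mathbb P^2(\mathbb C))=1$. A general rational plane curve of degree $d$ has $g$ nodes, which can be smoothed independently. They give $g$ disjoint vanishing cycles with connected complement. Zariski density follows from \cite[Thm.~4.4.1]{Deligne}.

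We apply Theorem \ref{hilbert} with $\delta=1$, for each $r<g$. Let $b$ lie outside the exceptional sets, and let $\rho$ be a representation of $\pi_1(X_b)$ of rank $r$. The class of $\rho|_\Pi$ is fixed by $G_K$, and hence by $\pi_1(B)$. So its restriction to $\pi_1(\Sigma)$ is fixed by $\Gamma$, and is trivial by Proposition \ref{top}. Since $\pi_1(\Sigma)$ is dense in $\Pi$, the theorem follows.
\end{proof}

\begin{corollary}\label{LLcor}
Fix $\ell$, $\delta$ and $d\geq5$. All smooth plane curves $X$ of degree $d$ with coefficients in $\cO_K$, outside a set of density zero, have the following property. If $[K':K]\leq\delta$ and $r<\sqrt{g+1}$, then every representation $\pi_1(X_{K'})\to\GL_r(\Ql)$ has finite image on $\pi_1(X_{\overline K})$.
\end{corollary}

\begin{proof}
By Theorem \ref{hilbert}, the restriction of such a representation to $\pi_1(\Sigma)$ has a finite orbit under $\Gamma$. By Salter's theorem \cite{Salter}, $\Gamma$ has finite index in the mapping class group. Finally, a complex representation of $\pi_1(\Sigma)$ of rank $r<\sqrt{g+1}$ with finite mapping class group orbit has finite image \cite[Thm.~1.2.1]{LL}. We apply this through an isomorphism $\Ql\cong\mathbb C$.
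\end{proof}

\begin{remark}\label{sharp}
If $X$ has a rational point, then $\pi_1(X)=\Pi\rtimes G_K$ acts on $(\Z_\ell[[\Pi]]/\mathfrak a^2)\otimes\Q_\ell$, where $\mathfrak a$ is the augmentation ideal. This representation has rank $2g+1$ and is not trivial on $\Pi$. Thus, for $100\%$ of the curves in the hyperelliptic family, the least rank of a local system which is not geometrically constant lies between $g$ and $2g+1$.
\end{remark}

\end{document}
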